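\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\pd}{\partial}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bk}{\Bbbk}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\se}{{\mathsf e}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[Kac-Schwarz Operators and the Bochner-Krall Problem]
{Kac-Schwarz Operators, Quantum Spectral Curves, and the Bochner-Krall Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a differential operator whose eigenpolynomials satisfy a recurrence of fixed length, we construct Kac-Schwarz operators from the span of the shifts of its wave function. The resulting quantum spectral curve shows that the operator is a Darboux transformation of a polynomial in a Jacobi operator, a Bessel operator, or an operator of an explicit hypergeometric family. As an application, we solve the Bochner-Krall problem in all orders: orthogonal polynomials are eigenfunctions of a differential operator if and only if their moment functional is a classical one plus distributions supported at endpoints with nonnegative integer exponent.
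\end{abstract}

\maketitle

\section{Introduction}

In this paper, we use Kac-Schwarz operators to classify, up to Darboux transformations, the differential operators whose eigenpolynomials obey a recurrence of fixed length. We then determine all orthogonal polynomials which are eigenfunctions of a differential operator.

\subsection{The Bochner-Krall problem}

A linear functional $u$ on $\bC[z]$ is quasi-definite if there are monic polynomials $p_n$ of degree $n\geq0$ such that $u(p_ip_j)=0$ exactly when $i\neq j$. It is a Bochner-Krall functional if moreover
\begin{equation}\label{eq-eigen}
Lp_n=\theta(n)p_n\quad(n\geq0),\qquad L=\sum_{i=0}^m b_i(z)\pd^i,\quad \pd=\frac{d}{dz},
\end{equation}
for some operator $L$ of order $m\geq1$ and some numbers $\theta(n)$. The problem of finding all such $u$ goes back to Bochner \cite{bo} and Krall \cite{kr1}.

For $m=2$ one obtains the operators $\cD=\sigma\pd^2+\tau\pd$ below, where $(\sigma w)'=\tau w$:
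\begin{equation}\label{eq-table}
\begin{array}{l|c|c|c}
&\sigma&\tau&w\\ \hline
\text{Hermite}&1&-2z&e^{-z^2}\\
\text{Laguerre}&z&\alpha+1-z&z^\alpha e^{-z}\\
\text{Jacobi}&1-z^2&\beta-\alpha-(\alpha+\beta+2)z&(1-z)^\alpha(1+z)^\beta\\
\text{Bessel}&z^2&(\alpha+2)z+2&z^\alpha e^{-2/z}
\end{array}
\end{equation}
Here $\alpha,\beta\in\bC$. An \emph{endpoint} is a simple zero of $\sigma$, and its \emph{exponent} is the exponent of $w$ there. Differential operators act on functionals by $u'(f)=-u(f')$ and $(gu)(f)=u(gf)$. A functional is supported at $c$ if a power of $z-c$ kills it. A \emph{classical functional} is a nonzero solution of $(\sigma v)'=\tau v$, where no endpoint has a negative integer exponent. In the first three cases $v$ is a multiple of integration against $w$, continued analytically in $\alpha,\beta$.

We prove the following (see \S\ref{sec-BK}):

\begin{Theorem}\label{thm-BK}
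A quasi-definite functional $u$ is a Bochner-Krall functional if and only if, after a complex affine change of $z$,
\begin{equation}\label{eq-BK}
u=v+\sum_c\ve_c,
\end{equation}
where $v$ is classical, $c$ runs over the endpoints whose exponent is a nonnegative integer, and $\ve_c$ is supported at $c$. In this case every operator \eqref{eq-eigen} has even order, and $b_m$ is a constant multiple of $\sigma^{m/2}$.
\end{Theorem}

\begin{Corollary}\label{cor-pos}
Let $\nu$ be a positive measure on $\mathbb R$ with finite moments and infinite support. Its orthogonal polynomials satisfy an equation \eqref{eq-eigen} if and only if, up to a real affine change of $z$ and a positive factor, $\nu$ is one of
\begin{gather*}
e^{-z^2}dz,\qquad z^\alpha e^{-z}\mathbf 1_{z>0}\,dz+A\delta_0,\\
(1-z)^\alpha(1+z)^\beta\mathbf 1_{|z|<1}\,dz+A\delta_1+B\delta_{-1}.
\end{gather*}
Here $\alpha,\beta>-1$ and $A,B\geq0$, with $A=0$ unless $\alpha\in\bZ$, and $B=0$ unless $\beta\in\bZ$.
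\end{Corollary}

This confirms the conjecture, going back to Magnus, that only classical weights with masses at their endpoints occur; see the survey \cite{eklw}. Krall showed that $m$ is even and settled $m=4$ \cite{kr1,kr2}. To our knowledge, the best earlier results in arbitrary order concern operators with constant leading coefficient \cite{kyy} and positive measures with compact support \cite{kl,brs}. Operators for the functionals \eqref{eq-BK} were constructed in \cite{kk1,kk2,ghh,gy,il}. Thus the new part of Theorem \ref{thm-BK} is that the list is complete. We include a short proof of the converse for completeness.

\subsection{Recurrences of arbitrary length}

Orthogonality amounts to a three-term recurrence. The algebraic Bochner-Krall problem of Horozov, Shapiro and Tater \cite{hst} asks for all operators \eqref{eq-eigen} whose monic eigenpolynomials satisfy
\begin{equation}\label{eq-rec}
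zp_n=p_{n+1}+\sum_{j=0}^d\gamma_j(n)p_{n-j}
\end{equation}
for a fixed $d\geq0$. Horozov \cite{ho} found the solutions
\begin{equation}\label{eq-hyp}
D+q(Q),\qquad D=z\pd,\quad Q=z^{-1}R(D),
\end{equation}
where $q$ and $R\neq0$ are complex polynomials with $q(0)=R(0)=0$. They include the Hermite and Laguerre operators up to constant factors. It is conjectured in \cite{hst} that, up to Darboux transformations, there are no further solutions beyond the classical ones, and that the differential and difference operators have the same order. We prove this in the following form (see \S\ref{sec-KS}):

\begin{Theorem}\label{thm-alg}
Let monic polynomials $p_n$ of degree $n$ satisfy \eqref{eq-eigen}. Suppose that \eqref{eq-rec} holds for all large $n$, with $d$ minimal. Then, after an affine change of $z$,
\begin{equation}\label{eq-darboux}
L\,S=S\,\Theta(L_0),
\end{equation}
where $\Theta$ is a polynomial, $S\neq0$ is a differential operator with rational coefficients, and $L_0$ is a Jacobi operator, a Bessel operator, or an operator \eqref{eq-hyp}. The order of $L_0$ is $d+1$. For large $n$, the operator $S$ sends the eigenpolynomial of $L_0$ of degree $n$ to a nonzero multiple of $p_n$.
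\end{Theorem}

The relation \eqref{eq-darboux} is a Darboux transformation in the usual sense. Indeed, $\Theta(L_0)$ preserves $\ker S$, and its characteristic polynomial $h$ there satisfies $h(\Theta(L_0))=\tilde SS$ and $h(L)=S\tilde S$ for some $\tilde S$. For $d\geq2$ we do not list the operators $S$ which occur.

\subsection{Kac-Schwarz operators and quantum spectral curves}

Our method is taken from the work of Ji, Wang and Yang \cite{jwy} on BKP tau-functions. They pass from a wave function to the subspace $U$ spanned by its derivatives, with a basis $\Phi_0,\Phi_1,\dots$ ordered by degree. They then look for two Kac-Schwarz operators \cite{ks}, that is, operators preserving $U$. One of them, $Q$, raises the degree by one step. The other, $P$, annihilates $\Phi_0$ and is the quantum spectral curve.

We apply this scheme to a wave function which is not known explicitly. Shifts of $n$ replace the time derivatives, and the isotropy condition of \cite{jwy} is not needed. The operator $L$ preserves the span of the shifts, and this restricts the singularities of the wave function. The restrictions produce a subspace $U$ and an operator $Q$ raising the degree by exactly one step. The quantum spectral curve is then forced to be $L_0$ minus a scalar.

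Other ingredients also have precedents. Commutators with $z$ and rationality in the spectral parameter are standard in the bispectral problem \cite{dg,hst}. Grassmannians were brought to that problem by Wilson \cite{wi} and by Bakalov, Horozov and Yakimov \cite{bhy}. Lemma \ref{lem-index} is a form of Malgrange's index computation \cite{ma}.

The paper has four further sections. In \S\ref{sec-pre} we recall formal differential equations. In \S\ref{sec-wave} we determine the singularities of the wave function. In \S\ref{sec-KS} we construct the Kac-Schwarz operators and prove Theorem \ref{thm-alg}. Finally, \S\ref{sec-BK} treats orthogonal polynomials.

\section{Preliminaries of Formal Differential Equations}\label{sec-pre}

In this section, we recall some facts from \cite[Chapter 3]{ps} and prove an index estimate. Let $\bk$ be an algebraically closed field of characteristic zero. Put $O=\bk[[t]]$, $F=\bk((t))$ and $\vartheta=t\frac d{dt}$.

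\subsection{Formal solutions}

An \emph{exponential part} is an element $\vp\in t^{-1/N}\bk[t^{-1/N}]$ for some $N\geq1$. The least such $N$ is denoted by $N_\vp$, and it is the number of Galois conjugates of $\vp$. Let $|\vp|$ be the order of the pole of $\vp$, with $|0|=0$. Then $N_\vp|\vp|\geq1$ for $\vp\neq0$. Introduce a symbol $\se(\vp)$ with $\vartheta\se(\vp)=\vp\,\se(\vp)$, and put
\[
E_{\vp,x}=\se(\vp)\,t^x\,\bk((t^{1/N_\vp})),\qquad x\in\bk/\tfrac1{N_\vp}\bZ.
\]
This is an irreducible differential module of rank $N_\vp$ over $F$. It is isomorphic to $E_{0,x'}$ only if $\vp=0$ and $x-x'\in\bZ$. We call $E_{\vp,x}[\log t]$ a \emph{block}.

A \emph{formal solution} of a differential module of finite rank over $F$ is an $F$-linear map to a block which commutes with $\vartheta$. The formal solutions in a given block form a finite-dimensional $\bk$-space. It is stable under $\pd/\pd\log t$ and vanishes for all but finitely many blocks. The formal solutions have no common kernel.

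\subsection{Indicial polynomials}

Let $L=a_m\vartheta^m+\cdots+a_0$ have coefficients in $F$, with $a_m\neq0$. Define $\rho_\vp\in\frac1{N_\vp}\bZ$ and a nonzero polynomial $I_\vp$ by
\[
L\big(\se(\vp)t^x\big)=\se(\vp)\,t^{x-\rho_\vp}\big(I_\vp(x)+\text{positive powers of }t\big),
\]
and put $\mu_\vp=\deg I_\vp$. Conjugate exponential parts have the same $\rho$ and $\mu$. The solutions of $Ly=0$ with exponential part $\vp$ form a space of dimension $\mu_\vp$. The leading exponent of a nonzero solution in a block is a root of $I_\vp$.

Both $\rho_\vp$ and $\mu_\vp$ are additive under composition of operators. Since $L$ factors into first order operators over the field of Puiseux series, we have:
\begin{equation}\label{eq-rho}
\sum_\chi\mu_\chi=m,\qquad\rho_\vp=-\operatorname{ord}_ta_m+\sum_\chi\mu_\chi\,|\chi-\vp|.
\end{equation}

\begin{Lemma}\label{lem-index}
Let $\Lambda\subset E_{\vp,x}[\log t]$ be a finitely generated $O$-module with $\vartheta\Lambda\subset F\Lambda$ and $L\Lambda\subset\Lambda$. If $\rho_\vp\geq0$, then
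$\dim\ker(L|_\Lambda)\geq\rho_\vp\operatorname{rank}\Lambda$.
\end{Lemma}

\begin{proof}
We show that the index $\dim\ker-\dim\operatorname{coker}$ of $L$ on $\Lambda$ equals the right-hand side. Filtering by the degree in $\log t$, we may assume $0\neq\Lambda\subset E=E_{\vp,x}$. Then $F\Lambda=E$ by irreducibility. Let $E^{j}$ consist of the series whose exponents lie in $x+j+\mathbb Q_{\geq0}$. For large $j$ we have $E^j\subset\Lambda$, and $L:E^{j+\rho_\vp}\to E^j$ is bijective. Hence the index is $\dim E^j/E^{j+\rho_\vp}=N_\vp\rho_\vp$.
\end{proof}

\section{The Wave Function and Its Singularities}\label{sec-wave}

In this section and the next, we assume the hypotheses of Theorem \ref{thm-alg}.

\subsection{The span of the wave function}

The operator $L$ does not raise the degree of any polynomial. So each $b_i$ is a polynomial of degree at most $i$, and
$Lz^n=\sum_{i=0}^m\theta_i(n)z^{n-i}$
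with polynomials $\theta_i$. Here $\theta_0=\theta$ is not constant, since $L$ is not a scalar.

Now regard $n$ as an indeterminate. Let $\bk$ be an algebraic closure of $\bC(n)$, and extend the shift $n\mapsto n+1$ to an automorphism $T$ of $\bk$. An element fixed by a positive power of $T$ lies in $\bC$, as its minimal polynomial shows. The map $T$ acts on
\[
\cH=z^n\,\bk((z^{-1}))
\]
through coefficients and exponents, and it commutes with $z$ and $\pd$.

The \emph{wave function} of $L$ is the solution $\psi(n)=\sum_{j\geq0}c_j(n)z^{n-j}$ of $L\psi=\theta(n)\psi$ with $c_0=1$. Its coefficients are the rational functions determined by
\[
\big(\theta(n)-\theta(n-j)\big)c_j(n)=\sum_{i=1}^{\min(j,m)}\theta_i(n-j+i)\,c_{j-i}(n).
\]
Every eigenvector of $L$ in $\cH$ is a multiple of some $\psi(n+j)=T^j\psi(n)$, $j\in\bZ$. The same definition applies to the operators $L_0$ of Theorem \ref{thm-alg}.

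For fixed $j$ and large integers $n$, the number $c_j(n)$ is the coefficient of $z^{n-j}$ in $p_n$. Expand $z\psi(n)$ in $\psi(n+1),\psi(n),\dots$. Each coefficient is a rational function which agrees with the one in \eqref{eq-rec} for large $n$. Therefore
\begin{equation}\label{eq-recpsi}
z\psi(n)=\psi(n+1)+\sum_{j=0}^d\gamma_j(n)\psi(n-j),
\end{equation}
with $\gamma_j\in\bC(n)$, and $\gamma_d\neq0$ if $d\geq1$.

Put $L^{(i)}=\sum_j\binom jib_j\pd^{j-i}$. Then
\begin{equation}\label{eq-leibniz}
[L^{(i)},z]=(i+1)L^{(i+1)},\qquad L(fy)=\sum_if^{(i)}L^{(i)}y.
\end{equation}
So a space stable under $z$ and $L$ is stable under every $L^{(i)}$. Since $L^{(m-1)}=mb_m\pd+b_{m-1}$, it is also stable under $b_m\pd$.

\begin{Lemma}\label{lem-d0}
One has $d=0$ if and only if $L=\theta((z-c)\pd)$ for some $c\in\bC$.
\end{Lemma}

\begin{proof}
For such an $L$ we have $p_n=(z-c)^n$ for large $n$, so $d=0$. Conversely, let $d=0$. Then $\bk[z]\psi(n)$ is spanned by the $\psi(n+j)$ with $j\geq0$, so $b_m\psi'/\psi\in\bk[z]$. Comparing this for $n$ and $n+1$ shows that $z-\gamma_0$ divides $b_m$. Thus $\gamma_0\in\bC$, and we translate it to $0$.

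Now $\psi=z^ng$ with $g\in1+z^{-1}\bC[[z^{-1}]]$, and $L=\theta(D-h)$ with $h=Dg/g$. Hence $b_m$ is a multiple of $z^m$, and so $h\in z^{-1}\bC[z^{-1}]$. If $h\neq0$, then $L(1)$ has a pole at $0$. Therefore $h=0$.
\end{proof}

This proves Theorem \ref{thm-alg} for $d=0$, with $L_0=D$ and $S=1$. From now on let $d\geq1$, and denote
\[
V=\operatorname{span}_\bk\{\psi(n+j)\}_{j\in\bZ},\qquad M=\bk(z)V\subset\cH.
\]
The space $V$ is stable under $T^{\pm1}$, $z$, $L$ and $b_m\pd$. The $\psi(n+j)$ are linearly independent, and the extreme coefficients of \eqref{eq-recpsi} are nonzero. So $V$ is finitely generated over $\bk[z]$ and $\dim V/zV=d+1$. Being torsion-free, $V$ is free of rank $d+1$. Thus $M$ is a differential module of rank $d+1$ over $\bk(z)$.

\subsection{Finite singular points}

Let $c\in\bk$ and $t=z-c$, and let $s=s_c$ be the order of $b_m$ at $c$. Formula \eqref{eq-rho} reads
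\begin{equation}\label{eq-rhoc}
\rho_\vp=m-s+\sum_\chi\mu_\chi|\chi-\vp|\geq0.
\end{equation}
Moreover $\rho_0=\max_i(i-\operatorname{ord}_cb_i)$ is positive. Otherwise every $b_i$ would be a constant multiple of $t^i$, contrary to Lemma \ref{lem-d0}.

For each block, let $\Lambda$ be the $O$-span of the spaces $y(V)$, where $y$ runs over the formal solutions of $M\otimes F$ in that block. For the block $F[\log t]$ we add $O$ to $\Lambda$. By \eqref{eq-leibniz}, each $\Lambda$ satisfies the hypotheses of Lemma \ref{lem-index}. Let $k_\vp$ be the total rank of those with exponential part $\vp$. Then $k_0\geq1$, and
\begin{equation}\label{eq-key}
\mu_\vp\geq k_\vp\,\rho_\vp.
\end{equation}
If $\rho_\vp>0$, every nonzero $\Lambda$ with exponential part $\vp$ contains a nonzero solution of $Ly=0$. Since $L$ is defined over $\bC$, so are the data $\vp,x$ of its block.

Let $\cF_c$ be the direct sum of the spaces $F\Lambda$. We call $c$ \emph{singular} if $\cF_c\neq F$. Singular points are zeros of $b_m$, because $b_m\pd V\subset V$.

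\begin{Proposition}\label{prop-finite}
After an affine change of $z$, one of the following holds.
\begin{itemize}
\item[(I)] No $c\neq0$ is singular, and $\cF_0=\bigoplus_x\bigoplus_{i<l_x}Fz^x(\log z)^i$. Here $x$ runs over finitely many complex numbers, distinct modulo $\bZ$, and $l_0\geq1$. The number $k=\sum_xl_x$ satisfies $k(m-s_0)\leq m$.
\item[(II)] $b_m$ is a constant multiple of $(1-z^2)^{m/2}$. Each of $\cF_{\pm1}$ equals $F\oplus F\log t$ or $F\oplus Ft^x$ with $x\in\bC\setminus\bZ$.
\item[(III)] $b_m$ is a constant multiple of $z^m$, and $\cF_0=F\oplus Fe^{2/z}z^x$ with $x\in\bC$.
\end{itemize}
\end{Proposition}

\begin{proof}
First suppose that $k_\vp>0$ at some point for some $\vp\neq0$, and write $N=N_\vp$. Then $k_\vp\geq N$, so \eqref{eq-rhoc} and \eqref{eq-key} give
\[
\mu_0\geq k_0\rho_0\geq\rho_0\geq m-s+N|\vp|\mu_\vp\geq\mu_\vp\geq k_\vp\rho_\vp\geq N\rho_\vp\geq N|\vp|\mu_0\geq\mu_0.
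\]
All these numbers are therefore equal and positive. Hence $s=m$, $k_0=1$, $k_\vp=N$, $N|\vp|=1$ and $\rho_\vp=|\vp|\mu_0$. By \eqref{eq-rhoc}, the last equality means that $\mu_\chi=0$ for $\chi\neq0,\vp$. So $\vp$ has no other conjugates, and $N=1$. The same chain gives $\mu_\chi>0$ whenever $k_\chi>0$, so no further exponential part occurs. After translating and scaling $z$, we are in case (III).

Otherwise only $\vp=0$ occurs. Each $\cF_c$ is stable under $\pd/\pd\log t$, so it has the shape described in (I). Also $k_0(m-s)\leq k_0\rho_0\leq\mu_0\leq m$. At a singular point $k_0\geq2$, so $s\geq m/2$, with equality only if $k_0=2$. Since $\deg b_m\leq m$, two singular points give case (II). At most one singular point gives case (I).
\end{proof}

\subsection{The point at infinity}

Now let $t=1/z$ and $M_\infty=M\otimes F$. Here we write exponents as exponents of $z$. Put $\iota=m-\deg b_m$. Then $\rho_0=0$, $I_0=\theta$, and
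\begin{equation}\label{eq-rhoinf}
\rho_\vp=-\iota+\sum_\chi\mu_\chi|\chi-\vp|.
\end{equation}

\begin{Proposition}\label{prop-inf}
There are $\xi\in\bC$ and an exponential part $\vp$ with complex coefficients and $N_\vp=d$, such that
\begin{equation}\label{eq-split}
M_\infty\cong\cH\oplus E,\qquad E=\se(\vp)\,z^{\xi-n/d}\,\bk((z^{-1/d})).
\end{equation}
The first projection extends the inclusion $M\subset\cH$. Moreover $\rho_\vp=0$ and $I_\vp(\xi-n/d)=\theta(n)$.
\end{Proposition}

\begin{proof}
The map $y\mapsto TyT^{-1}$ permutes the finitely many blocks $(\vp,x)$ which carry nonzero formal solutions. So some $T^r$ with $r>0$ fixes them all. For each such block, $\vp$ has complex coefficients and $T^rx-x\in\mathbb Q$. Hence $x\in an+\bC$ for some $a\in\mathbb Q$.

For each such block, let $\delta_j$ be the largest degree in $z$ of $y(\psi(n+j))/(\se(\vp)z^x)$, as $y$ runs over the formal solutions in that block. The $\delta_j$ are not all $-\infty$, and $\delta_{j+r}=\delta_j+ar$. If $a\geq0$ for all blocks, then the $\psi(n+j)$ with $j\leq0$ lie in a single lattice of $M_\infty$. This is impossible, since a lattice meets the free $\bk[z]$-module $V$ in a finite-dimensional space. So we may fix a block with $a<0$.

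The sequence $\delta_j-aj$ is periodic. Let it attain its maximum at $j_0$. If $d|a|<1$, the left-hand side of \eqref{eq-recpsi} at $n+j_0$ has larger degree than every other term. If $d|a|>1$, the same is true of the last term of \eqref{eq-recpsi} at $n+j_0+d$. Both are impossible, so $a=-1/d$.

Choose a nonzero formal solution $y$ in this block without logarithms, and put $y_j=y(\psi(n+j))$. If $y_j\neq0$, its leading exponent is $\xi_j-(n+j)/d$ with $\xi_j\in\bC$. This is not a root of $I_\vp$, which has complex coefficients. Comparing leading terms in $Ly_j=\theta(n+j)y_j$, we get
\[
\rho_\vp=0,\qquad I_\vp\big(\xi_j-(n+j)/d\big)=\theta(n+j).
\]
A nonconstant polynomial has no period, so $\xi_j=\xi$ is independent of $j$. In particular the nonzero $y_j$ are linearly independent. If $y_{j-1}=0$, then \eqref{eq-recpsi} at $n+j-1$ forces $y_j=0$. So two consecutive $y_j$ are nonzero. Their leading exponents differ by $1/d$, whence $N_\vp\geq d$.

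The inclusion in $\cH$ and the solution $y$ map $M_\infty$ onto two non-isomorphic irreducible modules, of ranks $1$ and $N_\vp$. They therefore map it onto the direct sum. Comparing ranks gives $N_\vp=d$ and \eqref{eq-split}.
\end{proof}

Write $|\vp|=\kappa/d$, where $\kappa\geq0$ is an integer.

\begin{Lemma}\label{lem-iota}
Suppose $\kappa>0$, and let $g=\gcd(\kappa,d)$. Then $\iota\geq m\kappa/(d+g)$. The inequality is strict if $g>1$.
\end{Lemma}

\begin{proof}
The $d$ conjugates of $\vp$ have $d/g$ different leading terms. Let $X$ consist of $0$ and one conjugate for each leading term. Distinct $\eta,\eta'\in X$ satisfy $|\eta-\eta'|=\kappa/d$. So for any $\chi$, at most one $\eta\in X$ has $|\chi-\eta|<\kappa/d$. It follows that
\[
\sum_{\eta\in X}|\chi-\eta|\geq\frac dg\cdot\frac\kappa d=\frac\kappa g,
\]
with strict inequality if $\chi\notin X$. All $\eta\in X$ have $\rho_\eta=0$. Summing \eqref{eq-rhoinf} over $X$ gives $(d/g+1)\iota\geq m\kappa/g$. If $g>1$, some conjugate $\chi$ of $\vp$ lies outside $X$. It has $\mu_\chi=\deg\theta>0$, so the inequality is strict.
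\end{proof}

\section{Kac-Schwarz Operators and Quantum Spectral Curves}\label{sec-KS}

In this section, we construct the subspace $U$ and its Kac-Schwarz operators, and deduce Theorem \ref{thm-alg}.

\subsection{Main result}

Let $\sigma$ be $z$, $1-z^2$ and $z^2$ in the cases (I), (II) and (III) respectively.

\begin{Theorem}\label{thm-curve}
In these three cases there is an operator $L_0$ of order $d+1$ which is, respectively, of the form \eqref{eq-hyp}, a Jacobi operator, and a Bessel operator, with the following properties. Its wave function $\psi_0(n)$ generates $V[\sigma^{-1}]$ over $\bk[z,\sigma^{-1}][\pd]$. Moreover $\theta=\Theta(\lambda)$ for a complex polynomial $\Theta$, where $L_0\psi_0=\lambda(n)\psi_0$.
\end{Theorem}

We will see that $b_m$ is invertible in $\bC[z,\sigma^{-1}]$ in all cases, so $\pd$ acts on $V[\sigma^{-1}]$. For the generation statement it then suffices to show that $\psi_0$ lies in $V[\sigma^{-1}]$ and generates $M$. Indeed, the quotient is then a finitely generated torsion module with a connection, and hence is zero.

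\subsection{The subspace $U$}

For each $c\in\bk$ choose a finitely generated $O$-module $\Lambda_c$ spanning $\cF_c$, with $\Lambda_c=O$ if $c$ is not singular. Define
\[
W=\{f\in M\mid y(f)\in\Lambda_c\text{ for all $c$ and all formal solutions $y$ at $c$}\}.
\]
Each local condition defines a lattice in $M\otimes F$, which is $V\otimes O$ when $b_m(c)\neq0$. So $W$ is a free $\bk[z]$-module of rank $d+1$ contained in $V[b_m^{-1}]$. Put
\[
U=W\cap z^n\,\bk[[z^{-1}]].
\]
A \emph{Kac-Schwarz operator} is a differential operator preserving $U$. Any operator with rational coefficients which preserves $z^n\bk[[z^{-1}]]$ and every $\Lambda_c$ is of this kind.

From now on $y$ denotes the projection to $E$ in \eqref{eq-split}. For $f\in M$, let $\deg f\in\frac1d\bZ\cup\{-\infty\}$ be the degree in $z$ of $y(f)/(\se(\vp)z^{\xi-n/d})$. Let $U_a=\{f\in U\mid\deg f\leq a\}$.

\begin{Lemma}\label{lem-U}
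Each $U_a$ is finite-dimensional, and $U_a\neq0$ for large $a$.
\end{Lemma}

\begin{proof}
By \eqref{eq-split}, $U_a=W\cap\Gamma_a$ for a lattice $\Gamma_a\subset M_\infty$. Since $W$ is free of full rank, both $\dim(W\cap\Gamma_a)$ and $\operatorname{codim}(W+\Gamma_a)$ are finite. Their difference increases by one when $a$ increases by $1/d$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-curve} in case (I)}

With the notation of Proposition \ref{prop-finite}, put
\[
\Lambda_0=\bigoplus_x\bigoplus_{i<l_x}Oz^x(\log z)^i,\qquad R(D)=\prod_x(D-x)^{l_x},\qquad Q=z^{-1}R(D).
\]
Then $R$ is a complex polynomial of degree $k$ with $R(0)=0$, and $R(D)\Lambda_0\subset z\Lambda_0$. Hence $D$ and $Q$ are Kac-Schwarz operators. They satisfy
\begin{equation}\label{eq-degQ}
\deg Df\leq\deg f+\frac\kappa d,\qquad\deg Qf\leq\deg f+\frac{k\kappa-d}d,
\end{equation}
with equalities if $\kappa>0$.

We have $Qz^{n+j}=R(n+j)z^{n+j-1}$ with $R(n+j)\neq0$. So $Q$ has no eigenvector in $\cH$, and it preserves no nonzero finite-dimensional subspace of $U$. By Lemma \ref{lem-U} and \eqref{eq-degQ}, this implies
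\[
k\kappa>d,\qquad U\cap\ker y=0.
\]
On the other hand, Proposition \ref{prop-finite} and Lemma \ref{lem-iota} give
\begin{equation}\label{eq-chain}
m\geq k(m-s_0)\geq k\iota\geq m\,\frac{k\kappa}{d+g}.
\end{equation}
Since $g$ divides $k\kappa-d>0$, equality holds throughout. Therefore $g=1$, $k\kappa=d+1$, and $b_m$ is a constant multiple of $z^{s_0}$.

Thus $Q$ raises the degree by exactly $1/d$. Let $\Phi_0$ be a nonzero element of $U$ of least degree, and put $\Phi_j=Q^j\Phi_0$. Subtracting leading terms shows that $\{\Phi_j\}_{j\geq0}$ is a basis of $U$. The vector $D\Phi_0$ has the same degree as $\Phi_\kappa$. So we obtain the quantum spectral curve:
\begin{equation}\label{eq-curve}
P\Phi_0=0,\qquad P=D+\sum_{j=0}^\kappa q_jQ^j,\qquad q_j\in\bk,\quad q_\kappa\neq0.
\end{equation}

We claim that $q_1,\dots,q_\kappa\in\bC$. Write $\se(\vp)^{-1}Q^j\se(\vp)=\sum_ih_{ji}D^i$. The $h_{ji}$ have complex coefficients. The degree in $z$ of $h_{j0}$ is $j/d$, and that of $h_{ji}$ is at most $(j-i\kappa)/d$. Apply $y$ to \eqref{eq-curve} and divide by $y(\Phi_0)$. Modulo terms of degree at most $0$, we get
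\[
\frac{D\se(\vp)}{\se(\vp)}+\sum_{j=1}^\kappa q_jh_{j0}\equiv0.
\]
This is a triangular linear system over $\bC$, which proves the claim.

Hence $L_0=P-q_0$ has the form \eqref{eq-hyp} and order $k\kappa=d+1$. Here $\lambda(n)=n$, so $\Theta=\theta$. The eigenvector $\Phi_0$ is a multiple of some $\psi_0(n-i)$, and it lies in $V[z^{-1}]$. Both of its components in \eqref{eq-split} are nonzero, so it generates $M$. Applying $T^i$ finishes the proof. \qed

\begin{Remark}
The pair satisfies $[P,Q]=-Q$, $Q\Phi_j=\Phi_{j+1}$ and $P\Phi_j=-j\Phi_j$. It is a multiplicative version of the pairs considered in \cite{jwy}.
\end{Remark}

\subsection{Proof of Theorem \ref{thm-curve} in cases (II) and (III)}

Here $\iota=0$. By Lemma \ref{lem-iota} we have $\vp=0$. Hence $d=1$ and $\theta(\xi-n)=\theta(n)$.

Choose the parameters of the Jacobi or Bessel weight $w$ so that, at each zero $c$ of $\sigma$, the part of $\cF_c$ without logarithms is $F+w^{-1}F$. This determines the parameters modulo $\bZ$. For any such choice, the module
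\[
\Lambda_c=(O+w^{-1}O)+(O\cap w^{-1}O)\log t
\]
spans $\cF_c$. We check that $\cD$ preserves it. It preserves $O$. It also preserves $w^{-1}O$, since $w\cD w^{-1}$ is the formal adjoint of $\cD$ and has polynomial coefficients. The last summand occurs only at an endpoint with an integer exponent, say $\alpha$. There
\[
\cD(f\log t)-(\cD f)\log t\equiv\alpha\,\sigma'(c)f(c)\,t^{-1}\pmod O.
\]
For $f\in O\cap w^{-1}O$, the right-hand side lies in $w^{-1}O$ if $\alpha>0$ and vanishes if $\alpha\leq0$.

So $L_0=\cD$ is a Kac-Schwarz operator, and it preserves each $U_a$. By Lemma \ref{lem-U} it has an eigenvector in $U$. After a shift by $T$, we get $\psi_0(n)\in V[\sigma^{-1}]$.

This vector generates $M$. Otherwise $\psi_0'/\psi_0\in\bk(z)$. Its residues at finite points would be complex numbers by Proposition \ref{prop-finite}, whereas their sum is $n$.

Consequently $y(\psi_0)$ is a nonzero eigenfunction of $\cD$ with eigenvalue $\lambda(n)$. Its leading exponent is $\xi_0-n$ for some $\xi_0\in\xi+\bZ$, and so $\lambda(\xi_0-n)=\lambda(n)$. This gives $\xi_0=-\alpha-\beta-1$ in the Jacobi case and $\xi_0=-\alpha-1$ in the Bessel case. Changing $\alpha$ by an integer, we may assume $\xi_0=\xi$. Then $\theta$ is invariant under $n\mapsto\xi_0-n$, so it is a polynomial in the quadratic polynomial $\lambda$. \qed

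\subsection{Proof of Theorem \ref{thm-alg}}

Let $\mathcal A=\bC[z,\sigma^{-1}][\pd]$. The leading coefficient of $L_0$ is invertible in $\mathcal A$, and its order is the rank of $M$. So by Theorem \ref{thm-curve}, the annihilator of $\psi_0$ in $\mathcal A\otimes\bk$ is generated by $L_0-\lambda$. Also $\psi=S_1\psi_0$ for a nonzero $S_1\in\mathcal A\otimes\bk$ of order at most $d$. It satisfies
\[
\big(L-\Theta(\lambda)\big)S_1\in(\mathcal A\otimes\bk)(L_0-\lambda).
\]
This linear condition on $S_1$ is defined over $\bC(\lambda)$. So it has a nonzero solution of order at most $d$ over $\bC(\lambda)$. After clearing denominators, this solution has the form $\sum_iA_i\lambda^i$ with $A_i\in\mathcal A$.

Put $S=\sum_iA_iL_0^i$. Then $S\psi_0$ is a nonzero eigenvector of $L$ with eigenvalue $\theta(n)$. Hence $S\psi_0=f(n)\psi$. Comparing leading terms gives $Sz^n=f(n)z^n+O(z^{n-1})$, where $f$ is a nonzero polynomial. The operator $LS-S\Theta(L_0)$ is independent of $n$ and kills $\psi_0=z^n+\cdots$, so it vanishes. This proves \eqref{eq-darboux}.

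Finally, let $n$ be a large integer, and let $\pi_n$ be the monic eigenpolynomial of $L_0$ of degree $n$. The rational function $S\pi_n-f(n)p_n$ is killed by $L-\theta(n)$, and its denominator has degree bounded by a constant $C$. If it were nonzero, its degree $n'$ would satisfy $-C\leq n'<n$ and $\theta(n')=\theta(n)$. This is impossible for large $n$. \qed

\section{Classification of Bochner-Krall Functionals}\label{sec-BK}

In this section, we prove Theorem \ref{thm-BK} and Corollary \ref{cor-pos}. Now $n$ is an integer, $\sigma,\tau,w$ are as in \eqref{eq-table}, and $A^*$ denotes the formal adjoint of $A$.

We use two elementary facts. First, no nonzero polynomial kills a quasi-definite functional. Second, suppose that a power of $\sigma$ kills $(\sigma u)'-\tau u$. Then $u'=(w'/w)u$ after inverting $\sigma$. So for any operator $A$ with polynomial coefficients and all large $N$,
\begin{equation}\label{eq-transfer}
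\sigma^NA(u)=\big(\sigma^Nw^{-1}A(w)\big)\,u.
\end{equation}

\subsection{Completeness of the list}

Let $u$ be a Bochner-Krall functional. Then \eqref{eq-rec} holds with $d=1$ and $\gamma_1(n)\neq0$ for all $n\geq1$.

\begin{Lemma}\label{lem-ideal}
The operator $L$ preserves no ideal $(z-c)^j\bC[z]$ with $j\geq1$.
\end{Lemma}

\begin{proof}
Otherwise $L$ has finitely many eigenvalues on the quotient. Since $|\theta(n)|\to\infty$, we get $p_n(c)=0$ for all large $n$. Running the recurrence backwards gives $p_0(c)=0$, which is false.
\end{proof}

\begin{Lemma}\label{lem-weight}
After an affine change of $z$, there are data \eqref{eq-table} such that $m=2r$, the coefficient $b_m$ is a constant multiple of $\sigma^r$, and
\begin{equation}\label{eq-pearson}
\sigma^{r-1}\big((\sigma u)'-\tau u\big)=0,\qquad L=w^{-1}L^*w.
\end{equation}
\end{Lemma}

\begin{proof}
An operator \eqref{eq-hyp} of order two has $(\deg R,\deg q)=(1,2)$ or $(2,1)$. After an affine change it is a multiple of a Hermite or Laguerre operator. So Theorem \ref{thm-alg} gives $LS=S\Theta(\cD)$ with $\cD$ from \eqref{eq-table}. Let $w_0$ be its weight. Comparing leading terms gives $m=2r$ and $b_m\in\bC\sigma^r$, where $r=\deg\Theta$.

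The operator $\Theta(\cD)$ is formally symmetric for $w_0$, so its second coefficient is $r(b_mw_0)'/w_0$. Write $S=h\pd^l+\cdots$. Comparing second coefficients in $LS=S\Theta(\cD)$ gives
\begin{equation}\label{eq-second}
\frac{b_{m-1}}{rb_m}=\frac{(b_mw)'}{b_mw},\qquad w=\frac{w_0\sigma^l}{h^2}.
\end{equation}
The left-hand side has poles only at zeros of $\sigma$. So all zeros and poles of $h$ are zeros of $\sigma$. Hence $w$ is, up to a constant, again a weight from the same row of \eqref{eq-table}. Let $\tau$ be the corresponding polynomial.

The $p_n$ form an orthogonal eigenbasis, so
\begin{equation}\label{eq-sym}
u(gLf-fLg)=0\qquad\text{for all }f,g\in\bC[z].
\end{equation}
Equivalently, $L^*(gu)=(Lg)u$ for all $g$. Expand this identity in the derivatives of $g$. Taking $g=1,z,z^2,\dots$ shows that it holds separately for the coefficient of each $g^{(i)}$. These are the well-known symmetry equations, see \cite{eklw}. For $i=m-1$ we get $r(b_mu)'=b_{m-1}u$. By \eqref{eq-second}, this is the first equation in \eqref{eq-pearson}. Now \eqref{eq-transfer} gives $w^{-1}L^*(gw)=Lg$ for all $g$, which is the second.
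\end{proof}

If an endpoint $c$ had a negative integer exponent $-j$, then $L=w^{-1}L^*w$ would preserve $(z-c)^j\bC[z]$. Lemma \ref{lem-ideal} excludes this.

Consider the operator $Jf=\sigma f'+\tau f$, whose transpose is $u\mapsto\tau u-(\sigma u)'$. Let $c$ be a zero of $\sigma$ and $t=z-c$. For $i\in\bZ$ we have $Jt^i=\omega_it^i+O(t^{i+1})$, where
\begin{equation}\label{eq-omega}
\omega_i=\begin{cases}\sigma'(c)(i+\alpha+1)&\text{at an endpoint with exponent }\alpha,\\ 2&\text{in the Bessel case.}\end{cases}
\end{equation}
Thus $\omega_i\neq0$ for $i\geq0$, and the transpose of $J$ is bijective on the functionals supported at $c$. By \eqref{eq-pearson} we can therefore write
\[
u=v+\sum_{\sigma(c)=0}\ve_c,\qquad(\sigma v)'=\tau v,
\]
with $\ve_c$ supported at $c$. Since $u$ is quasi-definite, $v\neq0$, so $v$ is classical.

It remains to show that $\ve_c=0$ unless $c$ is an endpoint with exponent in $\bZ_{\geq0}$. At any other zero $c$ of $\sigma$, formula \eqref{eq-omega} shows that $J$ is bijective on $\bC[z,t^{-1}]/\bC[z]$. So $v$ extends to a functional on $\bC[z,t^{-1}]$ with $v\circ J=0$.

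Let $f,g$ be polynomials, where $f$ vanishes to high order at the other zero of $\sigma$, if there is one. By Lagrange's identity,
\[
w(gLf-fLg)=(wg)Lf-fL^*(wg)=(\sigma wh)'=w\,Jh
\]
for some $h\in\bC[z,t^{-1}]$. So $v$ vanishes on $gLf-fLg$, and so does the functional supported at the other zero. By \eqref{eq-sym}, $\ve_c(gLf)=\ve_c(fLg)$. This holds for all $f$, since the jet of $f$ at $c$ was arbitrary.

It follows that $L$ preserves the ideal $\{f\mid f\ve_c=0\}$. If $\ve_c\neq0$, this ideal is $t^j\bC[z]$ with $j\geq1$, contrary to Lemma \ref{lem-ideal}. This proves \eqref{eq-BK}. A representation \eqref{eq-BK} determines $w'/w$ by \eqref{eq-transfer}, and hence determines $\sigma$ up to a constant. So the assertion about $b_m$ follows from Lemma \ref{lem-weight}.

\subsection{Existence of the operators}

Conversely, let $u=v+\ve$ as in \eqref{eq-BK} be quasi-definite. If $\ve=0$, then $\cD$ is symmetric for $u$ and does not raise degrees, so we may take $L=\cD$.

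Otherwise we are in the Laguerre or Jacobi case, with one exponent in $\bZ_{\geq0}$ and none in $\bZ_{<0}$. In the Jacobi case it follows that $\alpha+\beta\notin\bZ_{<0}$. So $v$ is quasi-definite. We argue in the spirit of the bispectral Darboux transformations of \cite{ghh,gy}. Let $\pi_n$ be the Laguerre or Jacobi polynomials in their standard normalization. Then $\cD\pi_n=-\lambda_n\pi_n$, with $\lambda_n=n$ or $\lambda_n=n(n+\alpha+\beta+1)$ respectively.

\begin{Lemma}\label{lem-S}
There is a nonzero operator $S$ with polynomial coefficients such that $S\pi_n\in\bC p_n$ for all $n$.
\end{Lemma}

\begin{proof}
Choose $k$ with $\sigma^k\ve=0$, and let $K=k\deg\sigma$. Let $A_0,\dots,A_K$ be the operators $\pd^j$ for $0\leq j\leq k$, together with $z\pd^j$ for $1\leq j\leq k$ in the Jacobi case.

The polynomials $\pd^j\pi_n$ are orthogonal for $\sigma^jv$. So $A_i\pi_n$ is $u$-orthogonal to all multiples of $\sigma^k$ of degree less than $n$. For $n\geq K$, a combination $\sum_ix_iA_i\pi_n$ therefore lies in $\bC p_n$ as soon as
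\begin{equation}\label{eq-system}
\sum_{i=0}^Kx_i\,u(gA_i\pi_n)=0
\end{equation}
for $g$ in a basis of the polynomials of degree less than $K$. We use the basis $z^l$ in the Laguerre case, and $(1\mp z)^l(1\pm z)^k$ in the Jacobi case, with $0\leq l<k$. We claim that for large $n$, each equation \eqref{eq-system} has coefficients polynomial in $\lambda_n$, after division by a nonzero factor.

In the Jacobi case, by the symmetry $z\mapsto-z$ it suffices to treat $g=(1-z)^l(1+z)^k$. Then $\ve_{-1}$ does not contribute. Put $G_n=\Gamma(n+\beta+1)/\Gamma(n+\alpha+\beta+1)$. Rodrigues' formula and integration by parts give, for $n>\max(i,j)$,
\begin{equation}\label{eq-rodrigues}
v\big((1-z)^i(1+z)^j\pd^j\pi_n\big)=C_{ij}\,G_n\prod_{i<s<j}(\lambda_n-\lambda_s).
\end{equation}
Here $C_{ij}$ is independent of $n$ and vanishes for $i\geq j$. So the contribution of $v$ is $G_n$ times a polynomial in $\lambda_n$. If $\ve_1\neq0$, then $\alpha\in\bZ_{\geq0}$, and the same holds for $\ve_1$ because
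\[
\pd^j\pi_n(1)=\frac{G_n}{2^j(\alpha+j)!}\prod_{s=-\alpha}^{j-1}(\lambda_n-\lambda_s).
\]
In the Laguerre case, $v(z^i\pd^j\pi_n)$ has the form \eqref{eq-rodrigues} with $G_n=1$, and $\pd^j\pi_n(0)=(-1)^j\binom{n+\alpha}{j+\alpha}$. This proves the claim.

There are $K$ equations in $K+1$ unknowns, so there is a nonzero polynomial solution $x_i(\lambda_n)$. Put $S=\sum_iA_i\,x_i(-\cD)$. The operators $A_i\cD^s$ have linearly independent principal symbols, so $S\neq0$. It has the required property for $n\geq n_0$, say. Finally, compose it on the right with $\prod_{n<n_0}(\cD+\lambda_n)$.
\end{proof}

The functional $S^*(p_ju)$ vanishes on $\pi_n$ for $n\neq j$. Hence it is a multiple of $\pi_jv$. By \eqref{eq-transfer}, the operator $S^\dagger=w^{-1}S^*w$ sends $p_j$ into $\bC\pi_j$. So $L=S\cD S^\dagger$ has positive order, and every $p_j$ is an eigenfunction of it. This completes the proof of Theorem \ref{thm-BK}. \qed

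\subsection{Proof of Corollary \ref{cor-pos}}

The listed measures give Bochner-Krall functionals by Theorem \ref{thm-BK}. Conversely, suppose that the functional $u$ of $\nu$ is a Bochner-Krall functional. The $p_n$ are real, so after taking a real or imaginary part we may assume that $L$ is real. In the original coordinate, the polynomials $\sigma$ and $\tau$ of Lemma \ref{lem-weight} can then be taken real, by $b_m\in\bC\sigma^r$ and \eqref{eq-second}.

For large even $N$, the functional $u_N=\sigma^Nu$ is positive definite and satisfies $(\sigma u_N)'=(\tau+N\sigma')u_N$. By the classical second order result \cite{bo,eklw}, after a real affine change $u_N$ is a positive multiple of a Hermite, Laguerre or Jacobi measure. These measures are determined by their moments, so $\sigma^N\nu$ equals that multiple. Therefore $\nu$ is a multiple of $w\,dz$ plus masses at the endpoints. Finiteness of $\nu$ gives $\alpha,\beta>-1$. By Theorem \ref{thm-BK}, a mass occurs only where the exponent is an integer. \qed

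\end{document}
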